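\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem}
\setlist[enumerate]{label=(\roman*)}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\zo}{\{0,1\}}
\newcommand{\pmo}{\{\pm1\}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\rv}[1]{\boldsymbol{#1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\negl}{\mathrm{negl}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Dec}{\mathrm{Dec}}
\newcommand{\Hyb}{\mathrm{Hyb}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cQ}{\mathcal{Q}}

\title{Pseudorandom noise separates computational from\\ statistical differential privacy}
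\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Differential privacy (Dwork, McSherry, Nissim, and Smith 2006) protects against adversaries with unlimited running time. Computational differential privacy (Mironov, Pandey, Reingold, and Vadhan 2009) only protects against efficient ones. Does this relaxation let a single trusted curator solve more tasks? The known separation (Ghazi, Ilango, Kamath, Kumar, and Manurangsi 2023) assumes differing-inputs obfuscation and keyless hash functions, and its task is to output obfuscated circuits. We give separations from standard assumptions.

First, one-way functions suffice to separate the two notions for counting queries. There is a family containing almost all subset-count queries that can be answered with maximum error $n^{1/2+\gamma}$ under computational privacy, for any constant $\gamma>0$, while statistical privacy forces error $\Omega(n)$. This family is not efficiently recognizable. Second, one-way functions and zaps, and hence the hardness of factoring, give a separating task whose utility is checkable in polynomial time. It is solvable with computational privacy at $\eps=n^{-1/3}$, and is impossible with statistical privacy even for polynomially large $\eps$ and constant $\delta$.

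Both proofs rest on one property of noise generated from a short seed: a random vector is nearly orthogonal to \emph{every} value that the noise can take.
\end{abstract}

\section{Introduction}

In the central model of differential privacy~\cite{DMNS06}, a curator holds a dataset of $n$ rows and publishes a randomized function of it. Changing one row must have little effect on the probability that any test accepts the output. The test may take exponential time, and so we call this \emph{statistical} differential privacy (SDP).

Some of the basic lower bounds in the area use this freedom. Dinur and Nissim~\cite{DN03} showed that an $n$-bit dataset can be reconstructed from answers to all of its subset counts if the answers have error $o(n)$. That attack takes exponential time. Their polynomial-time attack needs error $o(\sqrt n)$.

\paragraph{Computational differential privacy.}
In \emph{computational} differential privacy (CDP)~\cite{BNO08,MPRV09}, the tests are restricted to polynomial size. When the data is split between parties, this buys a great deal of accuracy~\cite{MMPRTV10}. For a single curator, Groce, Katz, and Yerukhimovich~\cite{GKY11} showed that it buys nothing in several broad settings. Vadhan~\cite[Open Problem 10.6]{Vad17} asked whether any task is solvable by a single curator with CDP and impossible with SDP.

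Ghazi, Ilango, Kamath, Kumar, and Manurangsi~\cite{GIKKM23} gave the first such task. Their proof assumes a form of differing-inputs obfuscation and a keyless collision-resistant hash function, in addition to witness-indistinguishable proofs. This leaves two questions. Does a separation follow from standard assumptions? And does CDP help for a natural task, such as answering counting queries? The second is raised in both~\cite[Section 10]{Vad17} and~\cite{GIKKM23}.

\subsection{This work}

We give a separation for each question. All of our lower bounds hold against SDP mechanisms with unlimited running time.

\paragraph{Counting queries.}
A counting query asks how many rows satisfy a predicate. The curator publishes a summary from which each query in a family $\cQ$ can be answered, and its error is the largest error over $\cQ$.

\begin{theorem}[See Theorem~\ref{thm:count} for the formal version]\label{intro:count}
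Assume that one-way functions exist and let $\gamma>0$. There is a family $\cQ$, containing all but a negligible fraction of the $2^n$ Dinur--Nissim queries, that an efficient CDP mechanism answers with error $n^{1/2+\gamma}$. Every SDP mechanism with constant $\eps$ and small constant $\delta$ has error $\Omega(n)$ on $\cQ$.
\end{theorem}

On this family, the gap between the two attacks of Dinur and Nissim is therefore inherent. The mechanism publishes a noisy histogram, and each answer is a sum of its entries. It differs from the textbook mechanism only in that its noise is pseudorandom.

\paragraph{Efficiently checkable utility.}
Each query in Theorem~\ref{intro:count} is easy to evaluate and to answer, but membership in $\cQ$ is hard to decide. One cannot efficiently check that a summary is accurate on all of $\cQ$. In~\cite{BCV16,GIKKM23}, a task is required to come with a polynomial-time \emph{utility function}, which decides whether an output is useful for a dataset. Our second result meets this requirement. It uses zaps~\cite{DN07}, which are two-message public-coin witness-indistinguishable proofs.

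\begin{theorem}[See Theorem~\ref{thm:zap} for the formal version]\label{intro:zap}
Assume that one-way functions and zaps exist and let $c$ be a constant. There is a task with a polynomial-time utility function that an efficient $n^{-1/3}$-CDP mechanism solves with probability $1-\negl(n)$. No $(n^c,\delta)$-SDP mechanism solves it with probability above $(1+o(1))\delta+\negl(n)$.
\end{theorem}

Both assumptions follow from the polynomial hardness of factoring~\cite{FLS99,DN07}, or of the decision linear problem in bilinear groups~\cite{GOS12}. The dependence on $\delta$ is optimal, since a $(0,\delta)$-SDP mechanism may ignore privacy with probability $\delta$. We in fact show that for almost every dataset, \emph{every} useful output determines a $1-o(1)$ fraction of the data.

\subsection{Extensions}

\paragraph{A larger gap.}
For queries that give each row a value in $[0,1]$, the gap in Theorem~\ref{intro:count} becomes nearly as large as it can be.

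\begin{theorem}[See Theorem~\ref{thm:linear} for the formal version]\label{intro:linear}
Assume that one-way functions exist and let $\gamma>0$. There is a family of $[0,1]$-valued linear queries that can be answered with error $n^\gamma$ under CDP and requires error $\Omega(n)$ under SDP with $\delta=o(1/n)$. With subexponentially secure one-way functions, the CDP error is $\mathrm{polylog}(n)$.
\end{theorem}

\paragraph{Minimal assumptions.}
If the curator may exchange a constant number of messages with the analyst, then Theorem~\ref{intro:zap} holds from one-way functions alone (Theorem~\ref{thm:interactive}). Conversely, any separation by an efficient non-interactive mechanism implies infinitely-often one-way functions (Proposition~\ref{prop:necessary}). The assumption in Theorem~\ref{intro:count} is thus essentially the weakest possible.

\section{Technical overview}

\subsection{Vectors that evade the noise}

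Consider a mechanism that adds independent noise to the $D$ coordinates of a vector. Replace its coins by the output of a pseudorandom generator on a seed $k\in\zo^\lambda$, where $\lambda\ll D$, and call the resulting noise vector $Z(k)$. The new mechanism is CDP. It also has only $2^\lambda$ possible noise vectors, and we use this to our advantage.

\begin{definition}[$\tau$-evades]\label{def:evade}
A vector $a\in\pmo^D$ \emph{$\tau$-evades} a map $Z:\zo^\lambda\to\mathbb Z^D$ if $|\ip a{Z(k)}|\le\tau$ for every $k\in\zo^\lambda$.
\end{definition}

If the noise has entries of size at most $B$, then a union bound over seeds shows that almost every vector $\tau$-evades $Z$ for $\tau\approx B\sqrt{D\lambda}$. Write $H$ for the set of these vectors. True noise has no such set: its own sign pattern is a random vector, so it lands in any fixed set of density close to $1$, and it has inner product $\Omega(D)$ with the noise.

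\subsection{The connection to privacy}

For this overview, let the dataset be $x\in\pmo^n$, let $D=n$, and think of $\tau$ as $n^{1/2+\gamma}$.

\paragraph{Proof overview of Theorem~\ref{intro:count}.}
The queries are $\ip ax$ for $a\in H$. The vector $y=x+Z(k)$ answers all of them to within $\tau$. Now suppose that some mechanism answers all of them to within $\alpha$. An unbounded attacker finds a dataset $x'$ that fits the answers. A random dataset $x$ is itself a member of $H$, and so $x$ and $x'$ must agree to within $2\alpha$ on the query $a=x$. This says that they differ in $O(\alpha)$ positions, which SDP forbids unless $\alpha=\Omega(n)$.

\paragraph{Proof overview of Theorem~\ref{intro:zap}.}
The lower bound above used two facts about the output: it is explained by some dataset $x'$, and it is accurate on the single query $a=x$. We make these the task. The curator must output a vector $y$ such that
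\[
y=x'+Z(k)\ \text{ for some }x'\in\pmo^n,\ k\in\zo^\lambda,
\qquad\text{and}\qquad \ip yx\ge n-\tau .
\]
If $x\in H$, then no choice of seed contributes more than $\tau$ to $\ip yx$. The rest has to come from $x'$, which must therefore be a near copy of $x$.

The second condition is easy to check. The first is an $\mathsf{NP}$ statement that does not mention $x$, so the curator can attach a proof of it. To keep the proof from leaking, the curator publishes two such vectors with a witness-indistinguishable proof that at least one has the required form. We can then change the dataset underneath one vector while the proof uses the other.

\section{Related work}

\paragraph{Earlier separations.}
The closest work is that of Ghazi et al.~\cite{GIKKM23}. Under the three assumptions listed above, they obtain an $\eps$-CDP mechanism for any constant $\eps>0$, and they rule out SDP mechanisms with constant $\eps$ and $\delta=n^{-27}$. Theorem~\ref{intro:zap} drops the obfuscation and the keyless hash function, weakens non-interactive witness-indistinguishable proofs to zaps, and improves all three parameters. We follow them in using such proofs to make a utility function efficient. The use of two copies goes back to Feige and Shamir~\cite{FS90}.

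Bun, Chen, and Vadhan~\cite{BCV16} used zaps and subexponentially secure one-way functions to separate \emph{efficient} CDP from \emph{efficient} SDP. Their task has an inefficient SDP mechanism. We borrow their device of storing the zap's first message in the rows. Biswas and Cormode~\cite{BC23} separate the two notions for \emph{verifiable} differential privacy, a model that adds soundness and zero-knowledge requirements to the definition.

\paragraph{Barriers.}
CDP mechanisms can be converted into SDP mechanisms when the output is low-dimensional and error is measured by a metric~\cite{GKY11,BCV16}. The same holds for black-box constructions that remain useful however their primitive is instantiated~\cite{GKY11}. Our outputs are high-dimensional, and our tasks depend on the generator. Adding pseudorandom noise is a standard example of a mechanism that is CDP but not SDP; what we show is that it can be more useful than every SDP mechanism.

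\paragraph{Evasive sets.}
We obtain the set $H$ from a tail bound for each short description, followed by a union bound. This argument was used to construct evasive sets by Goldreich and Krawczyk~\cite{GK92} and by Blanc, Koch, Lange, Strassle, and Tan~\cite{BKLST25}, and we adopt their term.

\section{Discussion and future work}

The advantage in Theorem~\ref{intro:count} concerns the worst query in $\cQ$, and an efficient observer cannot detect it. With either kind of noise, someone who knows the dataset can write down a badly answered query, namely the sign pattern of the noise. For true noise this query almost always lies in $\cQ$, and for pseudorandom noise it does not. In Theorem~\ref{intro:zap} the advantage is efficiently detectable, but the task is less natural.

Two problems remain open. Is there a separation for an efficiently recognizable family of counting queries? And do one-way functions suffice for Theorem~\ref{intro:zap} without interaction?

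\section{Preliminaries}

\paragraph{Notation.}
Random variables are in boldface and are uniform unless stated otherwise. We write $\dist$ for Hamming distance and $\negl(n)$ for $n^{-\omega(1)}$. The number of rows $n$ is also the security parameter, and is taken to be sufficiently large. The parameters of our constructions are computable in time $\poly(n)$.

\begin{fact}[Hoeffding's inequality]
If $\rv S$ is a sum of $D$ independent random variables, each lying in an interval of length $2B$, then each of the events $\rv S\ge\E\rv S+t$ and $\rv S\le\E\rv S-t$ has probability at most $\exp(-t^2/(2DB^2))$.
\end{fact}

\subsection{Privacy and utility}

A dataset is an element of $\cX^n$, where the members of $\cX$ are strings of length $\poly(n)$. Two datasets are \emph{neighbors} if they differ in at most one row. We write $\rv P\approx_{\eps,\delta}\rv Q$ if every test $T$ satisfies
\[
\Pr[T(\rv P)=1]\le e^\eps\Pr[T(\rv Q)=1]+\delta,
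\]
and likewise with $\rv P$ and $\rv Q$ exchanged. For sequences indexed by $n$, we write $\rv P\approx^c_\eps\rv Q$ if every polynomial-size circuit family $T$ satisfies both inequalities with some negligible $\delta$. The relation $\approx^c_\eps$ is preserved by applying a randomized polynomial-size circuit to both sides. Along a constant-length chain of such relations with bounded parameters, the parameters add.

\begin{definition}[SDP and CDP~\cite{DMNS06,DKMMN06,MPRV09}]
A mechanism $M$ is \emph{$(\eps,\delta)$-SDP} if $M(x)\approx_{\eps,\delta}M(x')$ for all neighbors $x,x'$. It is \emph{$\eps$-CDP} if $M(x)\approx^c_\eps M(x')$ for every sequence of pairs of neighbors.
\end{definition}

Any function of the output of an $(\eps,\delta)$-SDP mechanism is $(\eps,\delta)$-SDP. A \emph{utility function} is a predicate $u(x,o)$, and $M$ is \emph{$\beta$-useful} if $\Pr[u(x,M(x))=1]\ge\beta$ for every $x$.

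A \emph{linear query} is a map $q:\cX\to[0,1]$, extended to datasets by $q(x)=\sum_iq(x_i)$. It is a \emph{counting query} if it is $\zo$-valued. A mechanism for a family $\cQ$ comes with an \emph{evaluator} $\mathrm{Ans}$, and the \emph{error} of an output $o$ on $x$ is $\max_{q\in\cQ}|\mathrm{Ans}(o,q)-q(x)|$. Our upper bounds have efficient evaluators, and our lower bounds allow arbitrary ones.

\begin{fact}[Advanced composition~\cite{DRV10}]\label{fact:comp}
Let $\rv P$ and $\rv Q$ each have $d$ independent coordinates, with $\rv P_j\approx_{\eps_0,\delta_0}\rv Q_j$ for all $j$. For every $\lambda>0$ we have $\rv P\approx_{\eps_1,\delta_1}\rv Q$, where
\[
\eps_1=\eps_0\sqrt{2d\lambda}+d\eps_0(e^{\eps_0}-1)\qquad\text{and}\qquad\delta_1=d\delta_0+e^{-\lambda}.
\]
\end{fact}

\subsection{Cryptography}

All primitives are secure against polynomial-size circuits. Call a seed length $\lambda=\lambda(n)$ \emph{admissible} if $\omega(\log n)\le\lambda\le n$ and, for every polynomial $p$, there is a $\poly(n)$-time map $G:\zo^\lambda\to\zo^{p(n)}$ such that $G(\rv k)\approx^c_0\rv U$ for uniform $\rv U$.

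\begin{fact}[Pseudorandom generators~\cite{HILL99}]\label{fact:prg}
If one-way functions exist, then $\lceil n^\gamma\rceil$ is admissible for every rational $\gamma\in(0,1)$. If subexponentially secure one-way functions exist, then $\lceil\log n\rceil^C$ is admissible for some constant $C$.
\end{fact}

\begin{definition}[Zaps~\cite{DN07}]
Fix an $\mathsf{NP}$ relation with statements of length $\poly(n)$. A \emph{zap} consists of a randomized polynomial-time prover $P$ and a deterministic polynomial-time verifier $V$. Both take a first message $r\in\zo^\rho$, where $\rho=\poly(n)$.
\begin{enumerate}
\item \emph{Completeness:} $V(r,s,P(r,s,w))=1$ for every $r$ and every statement $s$ with witness $w$.
\item \emph{Soundness:} Most $r$ are \emph{sound}, meaning that $V(r,s,\pi)=0$ for all false $s$ and all $\pi$.
\item \emph{Witness indistinguishability:} $P(r,s,w)\approx^c_0P(r,s,w')$ for every sequence of first messages $r$ and statements $s$ with witnesses $w,w'$.
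\end{enumerate}
We say that zaps exist if every $\mathsf{NP}$ relation has one.
\end{definition}

\section{Pseudorandom noise and the vectors that evade it}

Every mechanism in this paper uses the noise given by the next lemma.

\begin{lemma}[Main lemma]\label{lem:noise}
Let $\lambda$ be admissible, $\eps\in[1/n,1]$, and $1\le d\le D\le\poly(n)$. There are integers
\[
B=O(\lambda^{3/2}\sqrt d/\eps)\qquad\text{and}\qquad\tau=O(\lambda^2\sqrt{dD}/\eps)
\]
and a polynomial-time map $Z:\zo^\lambda\to\{-B,\dots,B\}^D$ with the following properties.
\begin{enumerate}
\item If $v,v'\in\mathbb Z^D$ have polynomially bounded entries and differ in at most $d$ coordinates, by at most $2$ in each, then $v+Z(\rv k)\approx^c_\eps v'+Z(\rv k)$.
\item The set $H\subseteq\pmo^D$ of vectors that $\tau$-evade $Z$ has density at least $1-2^{-\lambda}$.
\item $\max_{a\in\pmo^D}\Pr[\,|\ip a{Z(\rv k)}|>\tau\,]\le\negl(n)$.
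\end{enumerate}
\end{lemma}

\paragraph{Construction.}
We use binomial noise, as in~\cite{DKMMN06}. Set
\[
R=\lceil32\sqrt{d\lambda}/\eps\rceil,\qquad m=\lambda R^2,\qquad B=\lambda R,\qquad\tau=\lceil2B\sqrt{D\lambda}\rceil .
\]
Split a string $U\in\zo^{2mD}$ into $D$ blocks of length $2m$. Let $W(U)_j$ be the number of ones in block $j$, minus $m$. Obtain $\overline W(U)$ from $W(U)$ by replacing each entry outside $[-B,B]$ with $0$. Finally, let $Z(k)=\overline W(G(k))$, where $G$ is a pseudorandom generator with $2mD$ output bits.

For uniform $\rv U$, Hoeffding's inequality gives
\begin{equation}\label{eq:tail}
\Pr[\,|W(\rv U)_j|>B\,]\le2e^{-B^2/m}=2e^{-\lambda}.
\end{equation}

\begin{claim}[True noise hides small shifts]\label{claim:binomial}
For $v,v'$ as in Lemma~\ref{lem:noise}(i), we have $v+W(\rv U)\approx_{\eps,\delta}v'+W(\rv U)$ with $\delta=(2d+1)e^{-\lambda}$.
\end{claim}

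\begin{proof}
Each coordinate of $W(\rv U)$ has mass function $p(t)=4^{-m}\binom{2m}{m+t}$. Since $2B\le m/2$, for $0\le t<2B$ we have
\[
1\le\frac{p(t)}{p(t+1)}=1+\frac{2t+1}{m-t}\le1+\frac{4B}{m/2}=1+\frac8R .
\]
By symmetry, $\ln p$ changes by at most $8/R$ between any two consecutive integers of $[-2B,2B]$. Hence $p(t)\le e^{\eps_0}p(t+s)$ whenever $|t|\le B$ and $|s|\le2$, where $\eps_0=16/R\le\eps/(2\sqrt{d\lambda})$. Together with~\eqref{eq:tail}, this gives $v_j+W(\rv U)_j\approx_{\eps_0,\delta_0}v'_j+W(\rv U)_j$ with $\delta_0=2e^{-\lambda}$.

Apply Fact~\ref{fact:comp} to the at most $d$ coordinates where $v$ and $v'$ differ. The other coordinates are independent of these and have the same law on both sides. Using $e^{\eps_0}-1\le2\eps_0$, the resulting parameter is at most $\eps/\sqrt2+\eps^2/(2\lambda)\le\eps$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:noise}]
\emph{Part (i).} Pseudorandomness gives $Z(\rv k)\approx^c_0\overline W(\rv U)$. By~\eqref{eq:tail}, $\overline W(\rv U)=W(\rv U)$ except with probability $2De^{-\lambda}$. This quantity and the $\delta$ of Claim~\ref{claim:binomial} are negligible because $\lambda=\omega(\log n)$. Therefore
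\[
v+Z(\rv k)\ \approx^c_0\ v+W(\rv U)\ \approx^c_\eps\ v'+W(\rv U)\ \approx^c_0\ v'+Z(\rv k).
\]

\emph{Part (ii).} Fix $k$. For uniform $\rv a$, the terms $\rv a_jZ(k)_j$ are independent, have mean zero, and lie in $[-B,B]$. So $\Pr[\,|\ip{\rv a}{Z(k)}|>\tau\,]\le2e^{-2\lambda}$. Summing over $k$ gives $\Pr[\rv a\notin H]\le2^{\lambda+1}e^{-2\lambda}\le2^{-\lambda}$.

\emph{Part (iii).} For each $n$, fix the $a$ that attains the maximum. The coordinates of $\overline W(\rv U)$ are independent, symmetric, and lie in $[-B,B]$, so $\Pr[\,|\ip a{\overline W(\rv U)}|>\tau\,]\le2e^{-2\lambda}$. A polynomial-size circuit with $a$ built in decides this event. Replacing $\rv U$ by $G(\rv k)$ thus changes its probability negligibly.
\end{proof}

\section{Proof of Theorem~\ref{intro:count}}

Let $\cX=[n]\times\pmo$, so that a row is an identifier and a bit. For $a\in\pmo^n$, define the counting query $q_a(i,b)=\mathbf 1[a_i=b]$. These are the subset counts of~\cite{DN03} in signed form. Write $\cQ_H=\{q_a:a\in H\}$.

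\begin{theorem}[Formal version of Theorem~\ref{intro:count}]\label{thm:count}
Let $\lambda$ be admissible and $\eps\in[1/n,1]$. There is a set $H\subseteq\pmo^n$ of density at least $1-2^{-\lambda}$ such that:
\begin{enumerate}
\item An efficient $\eps$-CDP mechanism has error $O(\lambda^2\sqrt n/\eps)$ on $\cQ_H$, on every dataset and with probability $1$.
\item For every constant $\eps'\ge0$ and every $(\eps',\delta)$-SDP mechanism, there is a dataset on which its error on $\cQ_H$ exceeds $n/(20e^{\eps'})$ with probability at least $1-2\delta-\negl(n)$.
\end{enumerate}
\end{theorem}

Theorem~\ref{intro:count} is the case where $\eps$ is constant and $\lambda=O(n^{\gamma/3})$, which Fact~\ref{fact:prg} allows.

\subsection{Statistical privacy prevents reconstruction}

Bounds of the following kind are well known (see e.g.~\cite{SNJ23}). We prove the form that we need.

\begin{lemma}\label{lem:recon}
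Let $A:\pmo^n\to\pmo^n$ be $(\eps',\delta)$-SDP and let $t=\lfloor n/(8e^{\eps'})\rfloor$. Then
\[
\Pr[\dist(A(\rv w),\rv w)\le t]\le3^{-t}+2\delta .
\]
\end{lemma}

\begin{proof}
Let $\rv\Delta=\dist(A(\rv w),\rv w)$ and $F(s)=\Pr[\rv\Delta\le s]$. Fix $w$ and $i$, and let $w'$ be $w$ with bit $i$ flipped. A string that agrees with $w$ at $i$ and is within distance $s$ of $w$ disagrees with $w'$ at $i$ and is within distance $s+1$ of $w'$. Apply privacy to the neighbors $w,w'$ and average over $w$:
\[
\Pr[A(\rv w)_i=\rv w_i,\ \rv\Delta\le s]\le e^{\eps'}\Pr[A(\rv w)_i\ne\rv w_i,\ \rv\Delta\le s+1]+\delta .
\]
Summing over $i$ gives $(n-s)F(s)\le e^{\eps'}(s+1)F(s+1)+n\delta$. For $s<2t$ we have $n-s\ge3n/4$ and $e^{\eps'}(s+1)\le n/4$, so $F(s)\le F(s+1)/3+4\delta/3$. Applying this for $s=t,\dots,2t-1$ proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:count}}

Take $Z$, $\tau$, and $H$ from Lemma~\ref{lem:noise} with $D=n$ and $d=2$.

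\paragraph{Proof of (i).}
Let $h(x)\in\mathbb Z^n$ be the sum of $b\,e_i$ over the rows $(i,b)$ of $x$, where $e_i$ is the $i$th basis vector. Then $q_a(x)=(n+\ip a{h(x)})/2$. The mechanism publishes $y=h(x)+Z(k)$ for a uniform seed $k$, and the evaluator answers $q_a$ with $(n+\ip ay)/2$. Changing a row changes at most two coordinates of $h(x)$, by at most $2$ each, so the mechanism is $\eps$-CDP by Lemma~\ref{lem:noise}(i). Its error on $q_a$ is $|\ip a{Z(k)}|/2$, which is at most $\tau/2$ for every $a\in H$ and every $k$.

\paragraph{Proof of (ii).}
Let $M$ be $(\eps',\delta)$-SDP and let $\alpha=n/(20e^{\eps'})$. For $w\in\pmo^n$, let $x^w$ be the dataset whose $i$th row is $(i,w_i)$. Define $A(w)$ as follows. Run $M(x^w)$ to get an output $o$, and return the first $w'$ such that $o$ has error at most $\alpha$ on $x^{w'}$, or a fixed string if there is none. Then $A$ is $(\eps',\delta)$-SDP.

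Suppose that $w\in H$ and that $o$ has error at most $\alpha$ on $x^w$. Then some $w'$ is found. Since $q_w\in\cQ_H$,
\[
\dist(w,w')=q_w(x^w)-q_w(x^{w'})\le2\alpha\le t,
\]
where $t$ is as in Lemma~\ref{lem:recon}. So for uniform $\rv w$, the error of $M(x^{\rv w})$ is at most $\alpha$ with probability at most $\Pr[\rv w\notin H]+3^{-t}+2\delta=2\delta+\negl(n)$. The same bound holds for some fixed $w$. \qed

\begin{remark}[A family that does not mention the generator]
The lower bound used only that $H$ has density $1-\negl(n)$. The complement of $H$ is computable from $n$ and has at most $2^{n-\lambda}$ elements, so each of them has Kolmogorov complexity at most $n-\lambda+O(\log n)$. Both parts of Theorem~\ref{thm:count} therefore also hold for the family of all $q_a$ such that $a$ has Kolmogorov complexity at least $n-\lambda/2$.
\end{remark}

\section{Proof of Theorem~\ref{intro:zap}}\label{sec:zap}

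\begin{theorem}[Formal version of Theorem~\ref{intro:zap}]\label{thm:zap}
Assume that one-way functions and zaps exist. For every integer $c\ge1$, there is a utility function, computable in deterministic polynomial time, such that:
\begin{enumerate}
\item An efficient $n^{-1/3}$-CDP mechanism is $(1-\negl(n))$-useful.
\item If an $(n^c,\delta)$-SDP mechanism is $\beta$-useful, then $\beta\le(1+o(1))\delta+\negl(n)$.
\end{enumerate}
\end{theorem}

We first treat the zap's first message $r$ as a fixed parameter, and remove it in Section~\ref{sec:together}.

\subsection{The task and the mechanism}

Take $Z$, $B$, $\tau$, and $H$ from Lemma~\ref{lem:noise} with
\[
\lambda=\lceil n^{1/20}\rceil,\qquad\eps=\frac1{3\lceil n^{1/3}\rceil},\qquad d=16n^c,\qquad D=nd .
\]
With these choices,
\[
\eta:=\tau/D=O\big(\lambda^2/(\eps\sqrt n)\big)=O(n^{-1/15}).
\]
We view a dataset with $n$ rows in $\pmo^d$ as a vector $x\in\pmo^D$.

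A \emph{statement} is a pair $(y_0,y_1)$ of vectors in $\{-B-1,\dots,B+1\}^D$. A \emph{witness} for it is a triple $(b,v,k)\in\zo\times\pmo^D\times\zo^\lambda$ with $y_b=v+Z(k)$. Let $(P,V)$ be a zap for this relation.

\paragraph{The task.}
Set $u_r(x,o)=1$ if and only if $o=(y_0,y_1,\pi)$ for a statement $(y_0,y_1)$, and
\begin{equation}\label{eq:task}
V(r,(y_0,y_1),\pi)=1,\qquad\ip{y_0}x\ge D-\tau,\qquad\ip{y_1}x\ge D-\tau .
\end{equation}

\paragraph{The mechanism.}
On input $x$, the mechanism $M_r$ draws independent seeds $k_0,k_1$ and sets $y_b=x+Z(k_b)$ for $b\in\zo$. It computes a proof $\pi$ from the witness $(0,x,k_0)$ and outputs $(y_0,y_1,\pi)$.

\begin{lemma}\label{lem:mech}
For every sequence of first messages $r$, the mechanism $M_r$ is $2\eps$-CDP and is $(1-\negl(n))$-useful for $u_r$.
\end{lemma}

\begin{proof}
The proof $\pi$ is always accepted. We have $\ip{y_b}x=D+\ip x{Z(k_b)}$, so by Lemma~\ref{lem:noise}(iii) the other two conditions in~\eqref{eq:task} fail with negligible probability.

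For privacy, let $\Hyb(v_0,v_1,b)$ be the output obtained by setting $y_j=v_j+Z(k_j)$ for $j\in\zo$ and computing $\pi$ from the witness $(b,v_b,k_b)$. We claim that for neighbors $x,x'$,
\[
\Hyb(x,x,0)\approx^c_\eps\Hyb(x,x',0)\approx^c_0\Hyb(x,x',1)\approx^c_\eps\Hyb(x',x',1)\approx^c_0\Hyb(x',x',0).
\]
This suffices, because the two ends are $M_r(x)$ and $M_r(x')$.

In the first step, the witness does not involve $k_1$. Consider the randomized circuit that has $x$ and $r$ built in, receives $y_1$, draws $k_0$, and computes $y_0$ and $\pi$. It maps $x+Z(\rv k_1)$ to $\Hyb(x,x,0)$ and maps $x'+Z(\rv k_1)$ to $\Hyb(x,x',0)$. The vectors $x$ and $x'$ differ in at most $d$ coordinates, by $2$ in each, so Lemma~\ref{lem:noise}(i) applies. The third step is the same with the two copies exchanged.

In the second step, fix the seeds $k_0,k_1$ that maximize the advantage of a given test. The two sides are then proofs of one fixed statement from two valid witnesses, so witness indistinguishability applies. The fourth step is the same.
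\end{proof}

\subsection{Every useful output reveals the dataset}

Let $\Dec(o)$ search for the first witness $(b,v,k)$ of the statement in $o$ and return $v$. If there is no such witness, it returns a fixed vector.

\begin{lemma}\label{lem:decode}
Let $x\in H$. If the statement $(y_0,y_1)$ in $o$ has a witness and satisfies both inequalities in~\eqref{eq:task}, then $\dist(\Dec(o),x)\le\eta D$. In particular, this holds whenever $r$ is sound and $u_r(x,o)=1$.
\end{lemma}

\begin{proof}
Let $(b,v,k)$ be the witness that $\Dec$ finds. Since $x$ $\tau$-evades $Z$,
\[
D-\tau\le\ip{y_b}x=\ip vx+\ip{Z(k)}x\le D-2\,\dist(v,x)+\tau .
\]
Hence $\dist(v,x)\le\tau=\eta D$.
\end{proof}

\begin{lemma}\label{lem:rows}
If $A:(\pmo^d)^n\to(\pmo^d)^n$ is $(n^c,\delta)$-SDP, then
\[
\Pr[\dist(A(\rv x),\rv x)\le\eta D]\le\frac{\delta+e^{-n^c}}{1-4\eta}.
\]
\end{lemma}

\begin{proof}
Call row $i$ \emph{recovered} if $\dist(A(\rv x)_i,\rv x_i)\le d/4$. Let $\rv x'$ be $\rv x$ with row $i$ resampled. Then $A(\rv x')$ is independent of $\rv x_i$, so $\Pr[\dist(A(\rv x')_i,\rv x_i)\le d/4]\le e^{-d/8}=e^{-2n^c}$ by Hoeffding's inequality. By privacy, row $i$ is recovered with probability at most $e^{-n^c}+\delta$. When $\dist(A(\rv x),\rv x)\le\eta nd$, at least $(1-4\eta)n$ rows are recovered. The lemma follows from Markov's inequality.
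\end{proof}

\subsection{Putting everything together: Proof of Theorem~\ref{thm:zap}}\label{sec:together}

We give each row a tag, so that $\cX=\zo^\rho\times\pmo^d$. A dataset consists of tags $r_1,\dots,r_n$ and a vector $x\in\pmo^D$. If all the tags equal some $r$, the utility of $o$ is $u_r(x,o)$. Otherwise every output is useful. This utility function is computable in polynomial time without advice.

\paragraph{Proof of (i).}
Apply Lemma~\ref{lem:noise} again, with the same $\lambda$ and $\eps$ and with both dimensions equal to $1$. This gives an integer noise $\rv\xi$ with $|\rv\xi|\le B_1$, where $B_1=O(\lambda^{3/2}/\eps)=o(n)$. The mechanism finds a most frequent tag $r$ and its multiplicity $N$. It outputs $M_r(x)$ if $N+\rv\xi\ge n-B_1$, and outputs $\bot$ otherwise. When all the tags agree the test always passes, so usefulness follows from Lemma~\ref{lem:mech}.

Now consider neighboring datasets with vectors $x,x'$ and multiplicities $N,N'$, so that $|N-N'|\le1$. If both $N$ and $N'$ are below $n-2B_1$, then both outputs are $\bot$. Otherwise, since $n-2B_1>n/2+1$, the same tag $r$ has a strict majority in both datasets. The two outputs are then the same efficient function of
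\[
(N+\rv\xi,\ M_r(x))\qquad\text{and}\qquad(N'+\rv\xi,\ M_r(x')).
\]
The two components are independent, so we may switch them one at a time. The first switch costs $\eps$ by Lemma~\ref{lem:noise}(i), and the second costs $2\eps$ by Lemma~\ref{lem:mech}. The total is $3\eps\le n^{-1/3}$.

\paragraph{Proof of (ii).}
Let $M$ be $(n^c,\delta)$-SDP and $\beta$-useful, and fix a sound $r$. Let $A(x)$ attach the tag $r$ to every row of $x$, run $M$, and apply $\Dec$. Then $A$ is $(n^c,\delta)$-SDP. With probability at least $\beta-2^{-\lambda}$, a uniform $\rv x$ lies in $H$ and the output of $M$ is useful. Lemmas~\ref{lem:decode} and~\ref{lem:rows} now give
\[
\beta-2^{-\lambda}\le\frac{\delta+e^{-n^c}}{1-4\eta},
\]
which is the claimed bound since $\eta=o(1)$. \qed

\begin{remark}[One bit per row]
If the proof system has no first message, as in~\cite{GOS12}, then the tags are unnecessary. Taking $d=1$ and using Lemma~\ref{lem:recon} in place of Lemma~\ref{lem:rows} gives a separation for datasets in $\pmo^n$. For every constant $\eps'$, an $(\eps',\delta)$-SDP mechanism is then at most $(2\delta+\negl(n))$-useful.
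\end{remark}

\section{Proof of Theorem~\ref{intro:linear}}

Let $D=n^4$ and $\cX=\pmo^D$. For $a\in\pmo^D$, let $q_a(z)$ be the fraction of coordinates on which $a$ and $z$ agree. With $h(x)=\sum_ix_i$, we have $q_a(x)=\frac n2+\frac{\ip a{h(x)}}{2D}$. As before, $\cQ_H=\{q_a:a\in H\}$.

\begin{theorem}[Formal version of Theorem~\ref{intro:linear}]\label{thm:linear}
Let $\lambda$ be admissible and $\eps\in[1/n,1]$. There is a set $H\subseteq\pmo^D$ of density at least $1-2^{-\lambda}$ such that:
\begin{enumerate}
\item An efficient $\eps$-CDP mechanism has error $O(\lambda^2/\eps)$ on $\cQ_H$, on every dataset and with probability $1$.
\item For every $(n,\delta)$-SDP mechanism, there is a dataset on which its error on $\cQ_H$ exceeds $n/32$ with probability at least $1-n\delta-\negl(n)$.
\end{enumerate}
\end{theorem}

Both parts of Theorem~\ref{intro:linear} follow by Fact~\ref{fact:prg}. To prove Theorem~\ref{thm:linear}, take $Z$, $\tau$, and $H$ from Lemma~\ref{lem:noise} with $d=D$.

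\paragraph{Proof of (i).}
Publish $y=h(x)+Z(k)$ and answer $q_a$ with $\frac n2+\frac{\ip ay}{2D}$. This is $\eps$-CDP by Lemma~\ref{lem:noise}(i), and the error is at most $\tau/(2D)=O(\lambda^2/\eps)$.

\paragraph{Proof of (ii).}
We use a fingerprinting argument in the style of~\cite{BUV14,DSSUV15}. Draw $\rv p$ uniformly from $[-1,1]^D$. Given $\rv p$, draw all the bits $\rv x_{ij}\in\pmo$ independently, with $\E[\rv x_{ij}\mid\rv p]=\rv p_j$. Write $\rv h=h(\rv x)$. Run the mechanism on $\rv x$, and let $\rv x'$ be the first dataset on which its output has error at most $n/32$, or a fixed dataset if there is none. The vector $\rv\mu=h(\rv x')/n\in[-1,1]^D$ is an $(n,\delta)$-SDP function of $\rv x$.

Each of the following events fails with negligible probability.
\begin{enumerate}[label=(\alph*)]
\item \emph{Every row $\rv x_i$ lies in $H$.} Each row is marginally uniform, so this fails with probability at most $n2^{-\lambda}$.
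\item \emph{$\|\rv h\|_2^2\ge n^2D/4$.} The variables $\rv h_j^2$ are independent, lie in $[0,n^2]$, and have mean at least $n^2\E[\rv p_j^2]=n^2/3$. So this fails with probability at most $e^{-D/72}$.
\item \emph{$\ip{\rv\mu}{\rv p}\le\frac{\ip{\rv\mu}{\rv h}}{n+2}+\frac D{10n}$.} Condition on $\rv x$ and $\rv\mu$. The $\rv p_j$ remain independent, and $(1+\rv p_j)/2$ has the beta distribution with parameters $1+(n\pm\rv h_j)/2$. Thus $\rv p_j$ has conditional mean $\rv h_j/(n+2)$. By Hoeffding's inequality, this fails with probability at most $e^{-D/(200n^2)}=e^{-n^2/200}$.
\end{enumerate}
Suppose that all three hold and that the error on $\rv x$ is at most $n/32$. For every $a\in H$ we then have $|q_a(\rv x)-q_a(\rv x')|\le n/16$, that is, $|\ip a{\rv h-n\rv\mu}|\le nD/8$. By (a) we may take $a=\rv x_i$. Summing over $i$ and using (b),
\[
n\ip{\rv h}{\rv\mu}\ge\|\rv h\|_2^2-n^2D/8\ge n^2D/8 .
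\]
By (c), for $n\ge8$,
\[
\sum_{i=1}^n\ip{\rv\mu}{\rv x_i-\rv p}=\ip{\rv\mu}{\rv h}-n\ip{\rv\mu}{\rv p}\ge\frac2{n+2}\cdot\frac{nD}8-\frac D{10}\ge\frac D{10}.
\]
So some $i$ has $\ip{\rv\mu}{\rv x_i-\rv p}\ge D/(10n)$.

Fix $i$, and let $\rv\mu'$ be computed like $\rv\mu$ after resampling row $i$ given $\rv p$. Conditioned on $\rv p$, the vectors $\rv\mu'$ and $\rv x_i$ are independent, so $\Pr[\ip{\rv\mu'}{\rv x_i-\rv p}\ge D/(10n)]\le e^{-n^2/200}$. By privacy, the same event with $\rv\mu$ in place of $\rv\mu'$ has probability at most $e^{n-n^2/200}+\delta$. A union bound over $i$ shows that the error on $\rv x$ is at most $n/32$ with probability at most $n\delta+\negl(n)$. The same bound holds for some fixed dataset. \qed

\section{The role of one-way functions}

\subsection{They suffice for interactive curators}

In an \emph{interactive task}, the curator exchanges messages with an analyst whose prescribed messages are uniformly random strings. The utility is a function of the dataset and the transcript. For CDP we require that the view of every polynomial-size analyst, honest or not, satisfy $\approx^c_\eps$ on neighboring datasets. For SDP we require privacy only against the honest analyst, which makes the lower bound stronger.

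\begin{fact}[\cite{GMW91,FS90,Nao91,HILL99}]\label{fact:wi}
If one-way functions exist, then every $\mathsf{NP}$ relation has a constant-round public-coin proof with an efficient prover, perfect completeness, negligible soundness error against unbounded provers, and witness indistinguishability against all polynomial-size verifiers.
\end{fact}

\begin{theorem}[Interactive analogue of Theorem~\ref{intro:zap}]\label{thm:interactive}
If one-way functions exist, then the conclusion of Theorem~\ref{thm:zap} holds for a constant-round interactive task.
\end{theorem}

\begin{proof}
Use the parameters and the relation of Section~\ref{sec:zap}, with untagged rows in $\pmo^d$. The curator sends a statement $(y_0,y_1)$ and then proves it using Fact~\ref{fact:wi}. A transcript is useful if the verifier accepts and both inequalities in~\eqref{eq:task} hold.

The CDP curator chooses its statement and witness as $M_r$ does. The proof of Lemma~\ref{lem:mech} applies with the analyst's view in place of $\pi$, since a polynomial-size circuit that holds a witness can simulate the interaction.

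For any curator, the verifier accepts a statement that has no witness with only negligible probability. If the curator is $\beta$-useful, Lemma~\ref{lem:decode} therefore shows that $\Dec$ recovers a uniform $\rv x$ to within distance $\eta D$ with probability at least $\beta-\negl(n)$. Lemma~\ref{lem:rows} completes the proof.
\end{proof}

\subsection{They are necessary}

The following adapts an argument of Goldreich~\cite{Gol90}. Here a one-way function may be computed by polynomial-size circuits and need only be hard for infinitely many $n$.

\begin{proposition}\label{prop:necessary}
If no such one-way function exists, then every efficient non-interactive $\eps$-CDP mechanism with $\eps=O(1)$ is $(\eps,\negl(n))$-SDP.
\end{proposition}

\begin{proof}
For each $n$, choose neighbors $x^0,x^1$ and a test $T$ that maximize
\[
\mathrm{Adv}(T)=\Pr[T(M(x^1))=1]-e^\eps\Pr[T(M(x^0))=1],
\]
and call the maximum $\delta$. Let $\rv b$ be a uniform bit and $\rv y=M(x^{\rv b})$. Set $\varphi(y)=\Pr[\rv b=1\mid\rv y=y]$ and $\theta=e^\eps/(1+e^\eps)$. Every test satisfies
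\[
\mathrm{Adv}(T)=2(1+e^\eps)\,\E\big[T(\rv y)(\varphi(\rv y)-\theta)\big],
\]
so the test $\mathbf 1[\varphi>\theta]$ attains $\delta$.

Let $\zeta$ be any inverse polynomial. Impagliazzo and Luby~\cite{IL89} showed that, in the absence of one-way functions, a polynomial-size circuit can sample a random preimage of a random output of any efficiently computable function, up to statistical distance $\zeta$, for all large $n$. Apply this to the map from $\rv b$ and the coins of $M$ to $\rv y$. Averaging the bit $b$ over $\lceil\zeta^{-2}\rceil$ sampled preimages gives an efficient estimate $\widehat\varphi$ with $\E|\widehat\varphi(\rv y)-\varphi(\rv y)|\le2\zeta$.

The efficient test $\mathbf 1[\widehat\varphi>\theta]$ differs from the optimal one only where $|\varphi-\theta|\le|\widehat\varphi-\varphi|$. Its advantage is thus at least $\delta-4(1+e^\eps)\zeta$, and CDP bounds this by a negligible function. Since $\zeta$ was an arbitrary inverse polynomial, $\delta$ is negligible.
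\end{proof}

\end{document}
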